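\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,geometry,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\La}{\Lambda}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\cum}{\operatorname{cum}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}

\title{Hyperscaling in the high-temperature phase of the three-dimensional Ising model: renormalized coupling, Lee--Yang gap and relaxation times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Scaling theory predicts that, below dimension four, the renormalized coupling constant of the Ising model stays positive as the critical point is approached from high temperature. We prove this for the nearest-neighbor model on $\Z^3$. With $\chi$ the susceptibility and $\xi$ the correlation length, we show that the $2n$-th field derivative of the pressure is of order $\chi^n\xi^{3(n-1)}$ for every $n$, and that the Lee--Yang gap is of order $(\chi\xi^3)^{-1/2}$. In particular, if the critical exponents exist, all gap exponents coincide and satisfy $2\Delta=\gamma+3\nu$.

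The starting point is the critical one-arm estimate of Li, Mei and Xia, which rests on a recent bubble bound of Huang. We deduce from it that the interface free energy of an annulus is bounded uniformly in the scale. This bound is monotone, so it extends to higher temperatures and to all external fields. As a second application, we show that the Glauber dynamics on $\Z^3$ mixes in polynomial time at criticality under arbitrary boundary conditions.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Given a finite set $\La\subset\Z^d$, an inverse temperature $\beta\geqslant0$ and a field $h\in\R^\La$, the Ising measure on $\{-1,1\}^\La$ is
\[
\mu_{\La,\beta,h}(\sigma)\propto\exp\Big(\beta\sum_{\{x,y\}\subset\La,\ x\sim y}\sigma_x\sigma_y+\sum_{x\in\La}h_x\sigma_x\Big)\,.
\]
A boundary condition is a particular choice of $h$. For $\beta$ at most the critical value $\beta_c$, let $\mu_\beta$ be the limit of $\mu_{\La,\beta,0}$ as $\La\uparrow\Z^d$, and let $G_\beta(x)=\mu_\beta(\sigma_0\sigma_x)$. When $\beta<\beta_c$, this function decays exponentially \cite{ABF}. The susceptibility, the correlation length and the higher susceptibilities are then defined by
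\[
\chi=\sum_xG_\beta(x)\,,\qquad \frac1\xi=-\lim_{n\to\infty}\frac{\ln G_\beta(ne_1)}n\,,\qquad \chi_{2n}=p^{(2n)}(0)\,,
\]
where $p(t)=\lim|\La|^{-1}\ln\mu_{\La,\beta,0}(e^{t\sum_x\sigma_x})$, the limit being taken along cubes. In particular $\chi_2=\chi$.

According to scaling theory \cite{Widom,Fisher}, when $d<4$, a cube of side $\xi$ behaves like one non-Gaussian spin of size $(\chi\xi^d)^{1/2}$. This leads to the \emph{hyperscaling} prediction
\begin{equation}\label{eq:hyper}
|\chi_{2n}|\asymp\chi\,(\chi\xi^d)^{n-1}\qquad\text{as }\beta\uparrow\beta_c\,.
\end{equation}
For $n=2$, it says that the renormalized coupling constant
\[
\lambda(\beta)=\frac{-\chi_4}{\chi^2\xi^d}
\]
stays away from zero and infinity. If $\chi$, $\xi$ and $|\chi_{2n+2}/\chi_{2n}|$ diverge as powers of $\beta_c-\beta$, with exponents $\gamma$, $\nu$ and $2\Delta_n$, then \eqref{eq:hyper} gives $2\Delta_n=\gamma+d\nu$ for all $n$.

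The upper bound on $\lambda$ is classical \cite{GJ,Schrader}. The lower bound depends on the dimension. It holds for $d=2$ \cite{Aizenman} and fails for $d>4$ \cite{Aizenman,Frohlich}, and the scaling limits are also Gaussian for $d=4$ \cite{AD}. For $d=3$, high-temperature series once suggested a small violation \cite{Baker}, while later numerical work supports hyperscaling \cite{PV}. We refer to \cite{FFS} for the history of the question and its role in constructive field theory.

The three-dimensional model \emph{at} $\beta_c$ has recently seen rapid progress. Pei \cite{Pei} proved polynomial decay of the one-arm probability, and non-Gaussian critical limits are the subject of \cite{Hua1,Hua2,CLMX,Wang}. The closest work to ours is that of Li, Mei and Xia \cite{LMX}. They prove the scaling relations between the two-point, one-arm and critical isotherm exponents, and obtain them up to constants by using a bubble bound of Huang \cite{Hua2}. These estimates do not transfer directly to $\beta<\beta_c$. One would need to know that $G_\beta$ is comparable to $G_{\beta_c}$ up to distance $\xi$, which amounts to Fisher's relation $\gamma=(2-\eta)\nu$. To our knowledge, that relation is open, as was the lower bound on $\lambda$.

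We avoid this comparison by working with the free energy of an interface between the two boundaries of an annulus. It can only decrease when $\beta$ is lowered or a field is added, so a bound at the critical point holds in all these situations. The principle that bounded crossing quantities should yield hyperscaling is familiar from percolation \cite{BCKS}.

Uniformity in the field also gives access to the Glauber dynamics. Polynomial relaxation at $\beta_c$ is due to Lubetzky and Sly \cite{LS} for $d=2$, and to Bauerschmidt and Dagallier \cite{BD} for $d>4$. The criterion of \cite{BD} gives a polynomial bound when the susceptibility diverges at the mean-field rate, which is not expected for $d=3$.

\subsection{Highlights and main contributions}

From now on $d=3$. No critical exponent is assumed to exist.

\begin{enumerate}
\item Our main result is Theorem~\ref{thm:hyper}. It proves \eqref{eq:hyper} for every $n$, and in particular
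\[
0<c\leqslant\lambda(\beta)\leqslant C\qquad\text{for all }\beta\in[\beta_c/2,\beta_c)\,.
\]
It also shows that the distance from the origin to the Lee--Yang zeros is of order $(\chi\xi^3)^{-1/2}$. For the planar model, this gap is compared with the mass in \cite{BCS}.
\item Theorem~\ref{thm:decoupling} shows that two sets whose distance is comparable to their size are independent up to a bounded factor. This holds at every scale, up to and including $\beta_c$, and in every external field.
\item Theorem~\ref{thm:dynamics} bounds the relaxation time of the Glauber dynamics in a box of radius $L$ by $C\min(L,\xi)^z$, for a finite, non-explicit $z$ and every external field. Corollary~\ref{cor:loja} deduces a \L{}ojasiewicz inequality at $\beta_c$ which is uniform in the volume.
\end{enumerate}

All three results use the critical estimates of Proposition~\ref{prop:input}. This is the only place where we import results from recent preprints. We prove nothing for $\beta>\beta_c$, and we do not obtain Fisher's relation.

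\subsection{Organization}

Section~\ref{sec:settings} collects the known results that we need and two lemmas valid for any finite ferromagnet. Section~\ref{sec:decoupling} proves the decoupling estimate, first at $\beta_c$ and then with exponential decay at scale $\xi$. Hyperscaling is proved in Section~\ref{sec:hyper}, and the dynamics is treated in Section~\ref{sec:dynamics}.

\subsection*{General notations}

We write $|\cdot|$ for the maximum norm, which also defines $\dist$ and $\diam$, and $|\cdot|_1$ for the $\ell^1$ norm. Let $\La_n=\{|x|\leqslant n\}$, $S_n=\{|x|=n\}$ and $M_A=\sum_{x\in A}\sigma_x$. The event that all spins of $A$ equal $+1$ is written $A^+$, and similarly for $A^-$. Conditioning on $(\La_n^c)^+$ means imposing plus boundary conditions on $\La_n$. We set
\[
g_\beta(n)=G_\beta(ne_1)\,,\qquad \pi_\beta(n)=\mu_\beta\big(\sigma_0\,\big|\,(\La_n^c)^+\big)\,,
\]
and drop $\beta$ when it is fixed. Constants $c,C>0$ may change from line to line. They never depend on $\beta$, the volume, the field or the scale, and $a\asymp b$ means $ca\leqslant b\leqslant Ca$.

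\section{Settings}\label{sec:settings}

\subsection{Ferromagnets and correlation inequalities}

A \emph{ferromagnet} is a measure $\mu_{J,h}\propto\exp(\sum_{\{x,y\}}J_{xy}\sigma_x\sigma_y+h\cdot\sigma)$ on $\{-1,1\}^V$, with $V$ finite, $J\geqslant0$ and $h\in\R^V$. This class is stable under fixing some spins, and under contracting a set to a single vertex.

We use the Griffiths and FKG inequalities freely \cite{FV}. Griffiths' inequalities apply to the indicators of $A^+$ and of $A^+\cup A^-$, which are nonnegative combinations of products of spins. Every marginal of a ferromagnet is log-supermodular \cite{KR}.

\medskip\noindent\emph{(Fields of arbitrary sign)} Ding, Song and Sun \cite[Theorem 1.1 and Corollary 1.3]{DSS} proved that, for all $h\in\R^V$ and $a\in[0,\infty)^V$,
\begin{equation}\label{eq:DSS}
\mu_{J,h+a}(\sigma_x)-\mu_{J,h}(\sigma_x)\leqslant2\mu_{J,a/2}(\sigma_x)\,,\qquad \Cov_{J,h}(\sigma_x,\sigma_y)\leqslant\mu_{J,0}(\sigma_x\sigma_y)\,.
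\end{equation}
Sending $a$ to infinity on a set $E$ gives
\begin{equation}\label{eq:pin}
\mu_{J,h}(\sigma_x\,|\,E^+)\leqslant\mu_{J,h}(\sigma_x)+2\mu_{J,0}(\sigma_x\,|\,E^+)\,.
\end{equation}
By a further limit, $h$ may take the value $+\infty$ in \eqref{eq:pin}.

\medskip\noindent\emph{(Cumulants)} Let $X=M_E$ for some $E\subset V$. By the Lee--Yang theorem \cite{Newman}, there are $\alpha_j>0$ such that
\begin{equation}\label{eq:LY}
\mu_{J,0}(e^{tX})=\prod_j\Big(1+\frac{t^2}{\alpha_j^2}\Big)\,,\qquad\text{hence}\qquad \frac{(-1)^{n-1}\cum_{2n}(X)}{(2n-1)!}=2\sum_j\alpha_j^{-2n}\,,
\end{equation}
where $\cum_k$ is the $k$-th cumulant. At zero field, the joint cumulant $u_4$ of any four spins is nonpositive \cite{Leb74}. For $\beta<\beta_c$, the pressure is smooth and $\chi_4=\sum_{x,y,z}u_4(0,x,y,z)$ \cite{Leb72,ABF}.

\medskip\noindent\emph{(The two-point function)} The function $g$ is nonincreasing, and
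\begin{equation}\label{eq:MMS}
g(|x|_1)\leqslant G(x)\leqslant g(|x|)\,,\qquad g(n+1)\geqslant g(n)\tanh\beta\,,\qquad g(2n+2)\leqslant\pi(n)^2\,.
\end{equation}
Monotonicity and the first statement are due to Messager and Miracle-Sol\'e \cite{MMS}, and the other two follow from Griffiths' inequalities. For $\beta<\beta_c$, reflection positivity makes $g$ the moment sequence of a positive measure on $[0,1]$, so that $g$ is log-convex \cite[Section 5]{AD}.

\subsection{The critical input}

\begin{proposition}[from \cite{Hua2,LMX,AD}]\label{prop:input}
At $\beta=\beta_c$, for all $1\leqslant r\leqslant R$,
\begin{equation}\label{eq:input}
\pi(r)^2\leqslant Cg(r)\,,\qquad g(r)\leqslant Cg(2r)\,,\qquad g(R)\leqslant C\frac rRg(r)\,.
\end{equation}
\end{proposition}

\begin{proof}
The bubble bound of \cite[Theorem 5.1]{Hua2}, see also \cite[Theorem 2.11]{CLMX}, states that at $\beta_c$
\begin{equation}\label{eq:UB}
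\sum_{x\in\La_r}G(x)^2\leqslant Cr^3g(r)^2\qquad\text{for all }r\geqslant1\,.
\end{equation}
By \cite[Proposition 1.3]{LMX}, \eqref{eq:UB} implies $\pi(r)\asymp\sqrt{g(r)}$, which gives the first inequality.

At least $r^3$ points satisfy $|x|_1\leqslant r$. Hence $r^3g(r)^2\leqslant\sum_{\La_{2r}}G^2\leqslant Cr^3g(2r)^2$, which is the second inequality.

The sliding-scale infrared bound \cite[Theorem 5.6]{AD} reads $R^{-2}\sum_{\La_R}G\leqslant Cr^{-2}\sum_{\La_r}G$. Its left side is at least $Rg(R)$. Its right side is at most $Crg(r)$, by Cauchy--Schwarz and \eqref{eq:UB}.
\end{proof}

\begin{remark}
We quote \eqref{eq:UB} and its attribution from \cite{LMX}, where it is labelled (UB). We have not checked its proof, and we know \cite{Hua1,Hua2,CLMX,Wang} only through the way they are cited there and in related work. The rest of the paper uses these works only through \eqref{eq:input}.
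\end{remark}

\subsection{The effective coupling between two sets}

For a ferromagnet $\mu=\mu_{J,h}$ and disjoint sets $A,B\subset V$, define
\[
K_h(A,B)=\frac14\ln\frac{\mu(A^+\cap B^+)\,\mu(A^-\cap B^-)}{\mu(A^+\cap B^-)\,\mu(A^-\cap B^+)}\,,\qquad K=K_0\,.
\]
Thus $2K(A,B)$ is the free energy of an interface between $A$ and $B$. If $A$ and $B$ are contracted to two spins $s_A,s_B$, the law of this pair is proportional to $\exp(K_hs_As_B+us_A+u's_B)$ for some $u,u'\in\R$. When $h=0$, the mean of $s_As_B$ is therefore $\tanh K$.

A set $S$ disjoint from $A\cup B$ \emph{separates} $A$ from $B$ if it meets every path from $A$ to $B$ whose edges have positive couplings.

\begin{lemma}\label{lem:K}
The following holds.
\begin{enumerate}
\item $K(A,B)$ is nondecreasing in $J$, $A$ and $B$, and $0\leqslant K_h(A,B)\leqslant K(A,B)$.
\item For every $h$ and all configurations $a,b$,
\[
e^{-8K(A,B)}\leqslant\frac{\mu_{J,h}(\sigma_A=a,\ \sigma_B=b)}{\mu_{J,h}(\sigma_A=a)\,\mu_{J,h}(\sigma_B=b)}\leqslant e^{8K(A,B)}\,.
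\]
\item $K(A\cup A',B)\leqslant K(A,B)+K(A',B)$.
\item If $S$ separates $A$ from $B$, then $\tanh K(A,B)\leqslant\tanh K(A,S)\,\tanh K(S,B)$.
\item For $\mu=\mu_{J,0}$, we have $1+\tanh K(A,B)\leqslant\mu(A^+|B^+)/\mu(A^+)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{(Item 1.)} Enlarging a set amounts to sending some couplings to infinity, so the monotonicity follows from Griffiths' inequalities. The bound $K_h\geqslant0$ is FKG. In the contracted model, subtract $u$ and $u'$ from the fields at $s_A$ and $s_B$. The covariance of these two spins becomes $\tanh K_h$, and \eqref{eq:DSS} bounds it by $\tanh K$.

\emph{(Item 2.)} Let $F(a,b)=\ln\mu_{J,h}(\sigma_A=a,\sigma_B=b)$. By supermodularity,
\[
0\leqslant F(a,b)-F(a,-)-F(-,b)+F(-,-)\leqslant4K_h\,.
\]
Therefore $|F(a,b)+F(a',b')-F(a,b')-F(a',b)|\leqslant8K$ for all $a,a',b,b'$. Exponentiate, clear denominators and sum over $a',b'$.

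\emph{(Item 3.)} By item 1 we may take $A$ and $A'$ disjoint. Consider the log-odds of $B^+$ against $B^-$ given the spins of $A\cup A'$. It increases by $4K(A\cup A',B)$ when these spins go from all minus to all plus. Flip $A$ first and $A'$ second. Each of the two increments is four times an effective coupling in a ferromagnet where the other set is fixed. Item 1 bounds them by $4K(A,B)$ and $4K(A',B)$.

\emph{(Item 4.)} Contracting $S$ as well increases the mean of $s_As_B$. Given $s_S$, the spins $s_A$ and $s_B$ are then independent, with means $s_S\tanh K(A,S)$ and $s_S\tanh K(S,B)$.

\emph{(Item 5.)} The events $A^+\cup A^-$ and $B^+\cup B^-$ are positively correlated. By spin-flip symmetry, this reads $\mu(A^+\cap B^+)+\mu(A^+\cap B^-)\geqslant2\mu(A^+)\mu(B^+)$. The left side equals $2\mu(A^+\cap B^+)/(1+\tanh K)$.
\end{proof}

On $\Z^3$, for $0\leqslant r\leqslant R$, let $\kappa_\beta(r,R)$ be the zero-field effective coupling between $\La_r$ and the complement of $\La_R$. It is the same in every finite volume containing $\La_{R+1}$, and $\tanh\kappa_\beta(0,R)=\pi_\beta(R)$.

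A maximal subset of $A$ with mutual distances larger than $r$ has at most $(1+\diam A/(r+1))^3$ points, and the boxes of radius $r$ around these points cover $A$. Items 1 and 3 thus give, in any finite $\La\subset\Z^3$,
\begin{equation}\label{eq:cover}
K(A,B)\leqslant\Big(1+\frac{\diam A}{r+1}\Big)^3\kappa_\beta(r,R)\qquad\text{if }r\leqslant R<\dist(A,B)\,.
\end{equation}

\subsection{The cost of a separating surface}

The next lemma is a finite-graph form of the surface estimate \cite[Proposition 3.1]{LMX}. The method comes from that work: one cancels the bias on a separator, patch by patch, and then changes the couplings with the means under control. Compensating fields also appear in \cite{CLMX}. We give a full proof because we need the estimate away from $\beta_c$ and in other geometries.

\begin{lemma}\label{lem:surface}
Let $\mu=\mu_{J,0}$, let $S$ separate $A$ from $B$, and let $b=\max_{x\in S}\mu(\sigma_x|A^+\cap B^+)$. Partition $S$ into $N$ patches. Suppose that $\Var_\mu(h\cdot\sigma)\geqslant w^2|h|_1^2$ for every $h\geqslant0$ supported in one patch, where $w>8b$. Then
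\begin{equation}\label{eq:surface}
1+\tanh K(A,B)\leqslant\frac{\mu(A^+|B^+)}{\mu(A^+)}\leqslant\exp\Big(\frac{4Nb^2}{w^2}\Big)\,.
\end{equation}
\end{lemma}

\begin{remark}\label{rem:infinite}
For $A=\La_r$, $B=\La_R^c$ and $S=S_s$ with $r<s\leqslant R$, the lemma also holds for $\mu_\beta$. Indeed, $b$ does not depend on the ambient box, and the two-point function converges on $S\times S$. One applies \eqref{eq:surface} in large boxes with $w'\in(8b,w)$ and passes to the limit.
\end{remark}

\begin{proof}
The first inequality is item 5 of Lemma~\ref{lem:K}.

\emph{(Step 1: disconnecting $A$ from $B$.)} For $0\leqslant J'\leqslant J$ and $h\in[0,\infty)^S$, set
\[
\Phi(J',h)=\ln\mu_{J',0}\big(\mathbf 1_{A^+\cap B^+}\,e^{-h\cdot\sigma}\big)\,,\qquad\Psi(J')=\min_{h\geqslant0}\Phi(J',h)\,.
\]
The function $\Phi$ is smooth. It is strictly convex in $h$, and coercive in $h$ uniformly in $J'$. The minimizer $h(J')$ is thus unique and continuous, and $\Psi$ is differentiable with $\nabla\Psi(J')=\nabla_{J'}\Phi(J',h(J'))$.

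Let $\nu=\mu_{J',-h(J')}(\,\cdot\,|A^+\cap B^+)$ and $m_x=\nu(\sigma_x)$. Optimality in $h$ gives $m\leqslant0$ on $S$. By \eqref{eq:DSS},
\[
\partial_{J'_{xy}}\Psi=\nu(\sigma_x\sigma_y)-\mu_{J',0}(\sigma_x\sigma_y)\leqslant m_xm_y\,.
\]
Fix $\varepsilon>0$ and let $J'$ maximize $\Psi(J')-\varepsilon|J'|_1$ over $0\leqslant J'\leqslant J$. If $J'_{xy}>0$, then $\partial_{J'_{xy}}\Psi\geqslant\varepsilon$, and so $m_xm_y>0$. Since $m=1$ on $A$, every vertex joined to $A$ by edges with $J'>0$ has $m>0$. Such a path cannot meet $S$, so it cannot reach $B$.

Hence $\sigma_A$ and $\sigma_B$ are independent under $\mu_{J',0}$. By Griffiths' inequalities,
\[
\Psi(J)-\varepsilon|J|_1\leqslant\Psi(J')\leqslant\Phi(J',0)\leqslant\ln\big(\mu(A^+)\mu(B^+)\big)\,.
\]
Letting $\varepsilon\to0$, we obtain
\begin{equation}\label{eq:step1}
\ln\frac{\mu(A^+|B^+)}{\mu(A^+)}\leqslant\sup_{h\geqslant0}\Big\{-\ln\mu\big(e^{-h\cdot\sigma}\,\big|\,A^+\cap B^+\big)\Big\}\,.
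\end{equation}

\emph{(Step 2: removing the conditioning.)} For $h\geqslant0$ supported in $S$, \eqref{eq:pin} gives
\[
\frac{d}{dt}\Big[\ln\mu\big(e^{-th\cdot\sigma}\,\big|\,A^+\cap B^+\big)-\ln\mu\big(e^{-th\cdot\sigma}\big)\Big]\geqslant-2b|h|_1\,.
\]
Integrate over $[0,1]$, then use spin-flip symmetry and FKG. Writing $h_i$ for the restriction of $h$ to the $i$-th patch, the expression in braces in \eqref{eq:step1} is at most
\[
2b|h|_1-\ln\mu(e^{h\cdot\sigma})\leqslant\sum_{i=1}^N\Big(2b|h_i|_1-\ln\mu(e^{h_i\cdot\sigma})\Big)\,.
\]

\emph{(Step 3: one patch.)} Let $v=w|h_i|_1$. By symmetry, $\mu(e^{h_i\cdot\sigma})\geqslant1+v^2/2$, so its logarithm is at least $v^2/4$ when $v\leqslant1$. By convexity along rays, it is at least $v/4$ when $v\geqslant1$. The $i$-th term above is therefore at most $2bv/w-\min(v,v^2)/4$. Since $b/w<1/8$, this is at most $4b^2/w^2$.
\end{proof}

\section{Decoupling inequalities}\label{sec:decoupling}

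\subsection{Statement and overview}

We use the convention $\xi(\beta_c)=\infty$.

\begin{theorem}\label{thm:decoupling}
Let $\beta\in[\beta_c/2,\beta_c]$, let $\La\subset\Z^3$ be finite, and let $A,B\subset\La$ be disjoint and nonempty. With $D=\diam A$ and $\varrho=\dist(A,B)$,
\begin{equation}\label{eq:decoupling}
K(A,B)\leqslant C\Big(1+\frac D\varrho\Big)^3e^{-c\varrho/\xi}\,.
\end{equation}
Consequently, for every $h\in\R^\La$, the law of $(\sigma_A,\sigma_B)$ under $\mu_{\La,\beta,h}$ has a density with respect to the product of its marginals whose logarithm is bounded in absolute value by eight times the right side.
\end{theorem}

\begin{remark}
In the wired FK-Ising model on an annulus, $e^{-2\kappa(r,R)}$ is the probability that no open path joins the two boundaries. The theorem bounds it from below for $R=2r$, uniformly in $r$. This is a three-dimensional estimate of Russo--Seymour--Welsh type.
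\end{remark}

At $\beta_c$, a direct use of Lemma~\ref{lem:surface} shows that the middle term of \eqref{eq:surface} is bounded, as in \cite{LMX}. This does not control $K$, for which that term must be smaller than $2$. In Section~\ref{subsec:critical}, a martingale argument finds a scale where it is close to $1$. Section~\ref{subsec:length} then uses the lemma below $\beta_c$ as a finite-size criterion.

\subsection{At the critical point}\label{subsec:critical}

\begin{proposition}\label{prop:annulus}
There is an integer $Q_0$ such that $\kappa_{\beta_c}(r,Q_0r)\leqslant1$ for all $r\geqslant1$.
\end{proposition}

\begin{proof}
Write $\mu=\mu_{\beta_c}$ and $A=\La_r$. For $n\geqslant r$, let
\[
\psi_n=\frac{\mu(A^+\,|\,\sigma_{\La_n^c})}{\mu(A^+)}\,.
\]
This is a nonnegative reverse martingale of mean $1$, and $\psi_n$ depends only on the spins of $S_{n+1}$.

\emph{(Step 1: the martingale is bounded.)} We claim that $\psi_n\leqslant C_0$ for all $n\geqslant3r+1$, with $C_0$ independent of $r$. By monotonicity in the boundary condition and the martingale property, it suffices to bound $\mu(A^+|B^+)/\mu(A^+)$ for $B=\La_{3r+1}^c$.

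Apply Lemma~\ref{lem:surface} with $S=S_{2r+1}$, so that $b\leqslant\pi(r)$. For $\varepsilon\leqslant1/3$ and $r\geqslant1/\varepsilon$, cut $S$ into $N\leqslant C\varepsilon^{-3}$ patches of diameter at most $\lfloor\varepsilon r\rfloor$. By \eqref{eq:MMS} and \eqref{eq:input}, we may take
\[
w^2=g(3\lfloor\varepsilon r\rfloor)\geqslant c\,\pi(r)^2/\varepsilon\,.
\]
For a small fixed $\varepsilon$ we have $w>8b$, and the claim follows from \eqref{eq:surface}. For the finitely many $r<1/\varepsilon$, use $\psi_n\leqslant1/\mu(A^+)$.

\emph{(Step 2: a sphere with small bias.)} Let $Q\geqslant8$ be an even integer and $n_j=4Q^jr$. Martingale increments are orthogonal, so $\sum_j\|\psi_{n_j}-\psi_{n_{j+1}}\|_{L^2(\mu)}^2\leqslant C_0$. There is thus $j<Q$ such that, with $n=n_j$ and $R=Qn$,
\[
\|\psi_n-\psi_R\|^2_{L^2(\mu)}\leqslant C_0/Q\,.
\]
Take now $S=S_{2n+2}$ and $B=\La_R^c$, and let $x\in S$. The function $\psi_n-\psi_R$ does not depend on the spins of $x+\La_n$, and $\psi_R$ does not depend on those of $x+\La_{R/2}$. Given the spins outside $x+\La_k$, the mean of $\sigma_x$ is at most $\pi(k)$ in absolute value. Hence
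\[
\mu(\sigma_x|A^+)=\mu\big(\sigma_x(\psi_n-\psi_R)\big)+\mu(\sigma_x\psi_R)\leqslant\pi(n)\sqrt{C_0/Q}+\pi(R/2)\,.
\]
By \eqref{eq:pin}, conditioning also on $B^+$ adds at most $2\pi(R/2)$. With \eqref{eq:input}, we get $b^2\leqslant Cg(n)/Q$, where $C$ does not depend on $Q$.

\emph{(Step 3: conclusion.)} Treat $S$ as a single patch. Its $\ell^1$ diameter is at most $16n$, so we may take $w^2=g(16n)\geqslant cg(n)$. Then $b^2/w^2\leqslant C/Q$. For $Q$ large, \eqref{eq:surface} gives $\tanh\kappa(r,R)\leqslant1/2$. Since $R\leqslant4Q^Qr$, we can take $Q_0=4Q^Q$.
\end{proof}

In the notation of Theorem~\ref{thm:decoupling}, it follows that
\begin{equation}\label{eq:Kbounded}
K(A,B)\leqslant C(1+D/\varrho)^3\qquad\text{for all }\beta\leqslant\beta_c\,.
\end{equation}
Indeed, if $\varrho>Q_0$, use \eqref{eq:cover} with $r=\lfloor(\varrho-1)/Q_0\rfloor$ and $R=Q_0r$, together with $\kappa_\beta\leqslant\kappa_{\beta_c}$. Otherwise use it with $r=R=0$ and $\kappa_\beta(0,0)=6\beta$. This proves Theorem~\ref{thm:decoupling} at $\beta_c$.

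\subsection{Below the critical point}\label{subsec:length}

We first extend the one-arm estimate to $\beta<\beta_c$.

\begin{lemma}\label{lem:onearm}
For all $\beta\leqslant\beta_c$ and $n\geqslant1$, we have $\pi_\beta(n)^2\leqslant Cg_\beta(n)$.
\end{lemma}

\begin{proof}
Let $F=\{x\in S_{n+1}:x_1=n+1\}$. Adding the six faces of $S_{n+1}$ one at a time in \eqref{eq:pin} gives $\pi_\beta(n)\leqslant12\mu_\beta(\sigma_0|F^+)$.

Let $k=\lceil n/2\rceil$, and let $\mu$ be the zero-field measure in a large cube centered at $ke_1$. Let $H$ be the part of the plane $\{x_1=k\}$ inside this cube, and $u=\mu(\sigma_0|\sigma_H)$. The set $H$ separates $0$ from $F$, and $K(F,H)\leqslant C$ by \eqref{eq:Kbounded}. Item 2 of Lemma~\ref{lem:K} then gives
\[
\mu(\sigma_0|F^+)=\mu(u|F^+)\leqslant C\mu(u^2)^{1/2}\,.
\]
By the Markov property and reflection in $H$, we have $\mu(u^2)=\mu(\sigma_0\sigma_{2ke_1})\leqslant g_\beta(n)$. Let the cube grow to $\Z^3$.
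\end{proof}

Fix $\beta\in[\beta_c/2,\beta_c)$. For a constant $\delta\in(0,1)$ chosen below, set
\[
P_r=\sum_{j=1}^rjg(j)\,,\qquad \ell=\min\{r\geqslant1:\ r^2g(r)\leqslant\delta P_r\}\,.
\]
Then $2\leqslant\ell<\infty$, since $P_1=g(1)$ and $g$ decays exponentially. Note also that $P_r\geqslant r^2g(r)/2$ and $P_r\geqslant g(1)\geqslant c$.

\begin{proposition}\label{prop:length}
There is a choice of $\delta$, independent of $\beta\in[\beta_c/2,\beta_c)$, such that
\begin{align}
\kappa(\ell,R)&\leqslant Ce^{-R/(5\ell)} &&\text{for }R\geqslant4\ell\,,\label{eq:kappaexp}\\
g(n)&\leqslant C(\ell/n)^{2-\delta}g(\ell) &&\text{for }1\leqslant n\leqslant\ell\,,\label{eq:short}\\
c\,g(\ell)e^{-Cn/\ell}\leqslant g(n)&\leqslant Cg(\ell)e^{-n/(5\ell)} &&\text{for }n\geqslant\ell\,.\label{eq:long}
\end{align}
In particular, $\xi\asymp\ell$ and $\chi\asymp\ell^3g(\ell)$.
\end{proposition}

\begin{proof}
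\emph{(Step 1: the coupling is small at scale $\ell$.)} In this step, constants do not depend on $\delta$. Apply Lemma~\ref{lem:surface} with $A=\La_\ell$, $B=\La_{4\ell}^c$ and $S=S_{2\ell+1}$, cut into six patches, each contained in a face. By Lemma~\ref{lem:onearm},
\[
b^2\leqslant\pi(\ell)^2\leqslant C\delta P_\ell/\ell^2\,.
\]
For a given face, let $\Sigma$ be the square of radius $4\ell$ with the same center and in the same plane. If $h\geqslant0$ is supported in that face, \eqref{eq:MMS} gives
\[
\Cov(h\cdot\sigma,M_\Sigma)\geqslant4P_\ell|h|_1\,,\qquad\Var(M_\Sigma)\leqslant|\Sigma|(1+8P_{8\ell})\leqslant C\ell^2P_\ell\,.
\]
In the last bound we used $P_{8\ell}\leqslant P_\ell+64\ell^2g(\ell)$. By Cauchy--Schwarz, we may take $w^2=cP_\ell/\ell^2$, so that $b^2/w^2\leqslant C\delta$. We now fix $\delta$ so small that \eqref{eq:surface} yields $\kappa(\ell,4\ell)\leqslant10^{-4}$.

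\emph{(Step 2: iteration.)} Let $0\leqslant r\leqslant\ell\leqslant R$. The sphere $S_{4\ell+1}$ separates $\La_r$ from $\La_{R+5\ell}^c$, and its distance to the latter set exceeds $R$. By item 4 of Lemma~\ref{lem:K} and \eqref{eq:cover},
\[
\tanh\kappa(r,R+5\ell)\leqslant9^3\,\kappa(\ell,R)\tanh\kappa(r,4\ell)\,.
\]
Take $r=\ell$ and use $u\leqslant2\tanh u$ on $[0,1]$. This gives $\kappa(\ell,R+5\ell)\leqslant e^{-1}\kappa(\ell,R)$, hence \eqref{eq:kappaexp}. Taking $r=0$ then gives $\pi(n)\leqslant C\pi(\ell)e^{-n/(5\ell)}$ for $n\geqslant\ell$. The upper bound in \eqref{eq:long} follows from $g(2n+2)\leqslant\pi(n)^2$, Lemma~\ref{lem:onearm} and the monotonicity of $g$.

\emph{(Step 3: short distances.)} For $2\leqslant r<\ell$, the definition of $\ell$ gives
\[
P_{r-1}=P_r-rg(r)\leqslant(1-\delta/r)P_r\,.
\]
Hence $P_n\leqslant((n+1)/\ell)^\delta P_{\ell-1}$ for $1\leqslant n<\ell$. Moreover, $P_{\ell-1}\leqslant\ell^2g(\ell-1)/\delta\leqslant C\ell^2g(\ell)$ by \eqref{eq:MMS}. Since $g(n)\leqslant2P_n/n^2$, this proves \eqref{eq:short}.

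\emph{(Step 4: lower bound.)} By log-convexity and \eqref{eq:short}, for $n\geqslant\ell$,
\[
\frac{g(n+1)}{g(n)}\geqslant\Big(\frac{g(\ell)}{g(\lfloor\ell/2\rfloor)}\Big)^{1/\lceil\ell/2\rceil}\geqslant e^{-C/\ell}\,.
\]
This completes \eqref{eq:long} and shows that $\xi\asymp\ell$. Finally, \eqref{eq:MMS}, \eqref{eq:short} and \eqref{eq:long} give $\ell^3g(\ell)\leqslant\chi\leqslant C\sum_{n\geqslant1}n^2g(n)\leqslant C\ell^3g(\ell)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decoupling} for $\beta<\beta_c$]
If $\varrho\leqslant4\ell$, use \eqref{eq:Kbounded}. Otherwise, \eqref{eq:cover} and \eqref{eq:kappaexp} give
\[
K(A,B)\leqslant(1+D/\ell)^3\kappa(\ell,\varrho-1)\leqslant C(1+D/\varrho)^3(\varrho/\ell)^3e^{-\varrho/(5\ell)}\,.
\]
In both cases \eqref{eq:decoupling} follows from $\ell\asymp\xi$. The last assertion is item 2 of Lemma~\ref{lem:K}.
\end{proof}

\section{Hyperscaling}\label{sec:hyper}

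\subsection{Main result}

Define the Lee--Yang gap by
\[
\theta(\beta)=\inf\big\{|t|:\ t\in\mathbb C,\ \mu_{\La,\beta,0}(e^{tM_\La})=0\text{ for some finite }\La\subset\Z^3\big\}\,.
\]

\begin{theorem}\label{thm:hyper}
For the nearest-neighbor Ising model on $\Z^3$, there exist $c,C>0$ such that the following holds for all $\beta\in[\beta_c/2,\beta_c)$.
\begin{enumerate}
\item For every $n\geqslant1$,
\[
\chi\,(c\chi\xi^3)^{n-1}\leqslant\frac{(-1)^{n-1}\chi_{2n}}{(2n-1)!}\leqslant\chi\,(C\chi\xi^3)^{n-1}\,.
\]
In particular, $\lambda(\beta)\asymp1$.
\item The Lee--Yang gap satisfies $c\leqslant\theta(\beta)^2\chi\xi^3\leqslant C$.
\end{enumerate}
\end{theorem}

\begin{remark}
The renormalized coupling is often defined with the second-moment correlation length. This makes no difference here, since Proposition~\ref{prop:length} gives $\sum_x|x|^2G(x)\asymp\chi\xi^2$.
\end{remark}

\subsection{The fourth cumulant}

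For positively correlated Gaussian variables, $\mathbb Ee^{t(X+Y)}/(\mathbb Ee^{tX}\,\mathbb Ee^{tY})$ is unbounded in $t$. Decoupling forbids this for two distant block spins, which forces their sum to have a large fourth cumulant.

\begin{lemma}\label{lem:four}
For $\beta\in[\beta_c/2,\beta_c)$, we have $-\chi_4\geqslant c\chi^2\xi^3$.
\end{lemma}

\begin{proof}
Let $A=\La_\ell$, $B=\La_\ell+4\ell e_1$, $X=M_A$ and $Y=M_B$. Work first with the zero-field measure $\mu$ in a large box, and write $q=-\cum_4(X+Y)$. Since $u-u^2/2\leqslant\ln(1+u)\leqslant u$ for $u\geqslant0$, \eqref{eq:LY} gives, for real $t$,
\[
\ln\mu(e^{t(X+Y)})\geqslant\frac{t^2}2\Var(X+Y)-\frac{t^4}{24}q\,,\qquad\ln\mu(e^{tX})\leqslant\frac{t^2}2\Var(X)\,,
\]
and the same upper bound for $Y$. By Theorem~\ref{thm:decoupling}, $\mu(e^{t(X+Y)})\leqslant C\mu(e^{tX})\mu(e^{tY})$. Therefore
\[
t^2\Cov(X,Y)-\frac{t^4}{24}q\leqslant C\qquad\text{for all }t\in\R\,.
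\]
Optimizing in $t$ gives $q\geqslant c\Cov(X,Y)^2$, and this inequality passes to the limit $\mu_\beta$.

Under $\mu_\beta$, Proposition~\ref{prop:length} gives $\Cov(X,Y)\geqslant\ell^6g(10\ell)\geqslant c\chi\ell^3$. Since $u_4\leqslant0$, we also have $q\leqslant|A\cup B|\,|\chi_4|$. Hence $|\chi_4|\geqslant c\chi^2\ell^3$, and $\ell\asymp\xi$.
\end{proof}

\begin{remark}
Since $u_4\leqslant0$, the proof also shows that the fourth cumulant of $(\chi\xi^3)^{-1/2}M_{\La_{5\ell}}$ stays away from zero. These variables are uniformly sub-Gaussian by \eqref{eq:LY}. None of their subsequential limits as $\beta\uparrow\beta_c$ is therefore Gaussian.
\end{remark}

\subsection{The zero-free region}

The next proof is an induction of Dobrushin--Shlosman type \cite{DS}, run on blocks of side $\ell$.

\begin{lemma}\label{lem:zerofree}
For $\beta\in[\beta_c/2,\beta_c)$, we have $\theta(\beta)\geqslant c(\chi\xi^3)^{-1/2}$.
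\end{lemma}

\begin{proof}
Fix a finite $\La$, and write $\mu=\mu_{\La,\beta,0}$ and $v=(\chi\ell^3)^{1/2}$. By \eqref{eq:LY}, it suffices to show that $\mu(e^{itM_\La})\neq0$ for real $t$ with $|t|\leqslant c/v$.

Tile $\Z^3$ with cubes of side $\ell$, indexed by $\Z^3$. A \emph{block} is a nonempty intersection of $\La$ with a cube, and distances between blocks are measured between their indices. For a union of blocks $U$ and a configuration $\tau$ on $\La\setminus U$, set
\[
Z_U(\tau)=\mu(e^{itM_U}\,|\,\tau)\,.
\]

\emph{(Step 1: the size of a block spin.)} Let $E\subset U$ be a block and $x\in E$. If $x+\La_n$ is contained in the cube of $E$, then $|\mu(\sigma_x|\tau)|\leqslant\pi(n)$, by the FKG and Griffiths inequalities. At most $6\ell^2$ points share the same largest such $n$. By Lemma~\ref{lem:onearm}, \eqref{eq:short} and $\pi(0)\leqslant C\sqrt{g(1)}$,
\[
|\mu(M_E|\tau)|\leqslant6\ell^2\sum_{n=0}^\ell\pi(n)\leqslant C\ell^2\sqrt{g(\ell)}\sum_{n=1}^\ell(\ell/n)^{1-\delta/2}\leqslant Cv\,.
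\]
The conditional variance of $M_E$ is at most $v^2$ by \eqref{eq:DSS}. Thus
\begin{equation}\label{eq:block}
\mu\big(|M_E|\,\big|\,\tau\big)\leqslant Cv\,.
\end{equation}

\emph{(Step 2: choice of constants.)} For an integer $k\geqslant2$, put $N=(2k+1)^3$ and $\varepsilon=1/(8N)$. If $W$ is a union of blocks at distance $k$ from a block $E$, Theorem~\ref{thm:decoupling} gives $K(E,W)\leqslant Ce^{-ck}$. We fix $k$, independent of $\beta$, so that always $e^{16K(E,W)}-1\leqslant\varepsilon$.

\emph{(Step 3: induction.)} For $|t|\leqslant c/v$ with $c$ small, we prove the following by induction on the number of blocks of $U$:
\begin{itemize}
\item[(a)] $Z_U(\tau)\neq0$ for all $\tau$;
\item[(b)] $|Z_U(\tau)/Z_U(\tau')-1|\leqslant\varepsilon$ whenever $\tau$ and $\tau'$ differ in only one block.
\end{itemize}
Both statements are clear for $U=\emptyset$.

Let $E$ be any block within distance $k$ of some block of $U$. Let $U'$, respectively $W$, be the union of the blocks of $U$ at distance larger than $k$, respectively exactly $k$, from $E$. The induction hypothesis applies to $U'$, and
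\[
Z_U(\tau)=\mu\big(e^{itM_{U\setminus U'}}\,Z_{U'}(\sigma_{\La\setminus U'})\,\big|\,\tau\big)\,.
\]
By the Markov property, the factor $Z_{U'}$ depends only on $\sigma_W$ and on the values of $\tau$ outside $E$. Write it as $Z_*\varphi(\sigma_W)$, where $Z_*\neq0$ is its value at $\sigma_W\equiv+1$. Changing the blocks of $W$ one at a time gives
\[
|\varphi-1|\leqslant(1+\varepsilon)^N-1\leqslant1/4\,.
\]
The set $U\setminus U'$ has at most $N$ blocks. By \eqref{eq:block}, if $c$ is small enough,
\begin{equation}\label{eq:approx}
\big|Z_U(\tau)/Z_*-\mu(\varphi|\tau)\big|\leqslant CN|t|v\leqslant\varepsilon/8\,.
\end{equation}
In particular $|Z_U(\tau)/Z_*|\geqslant1/2$. Choosing $E\subset U$ proves (a).

For (b), let $E$ be the block where $\tau$ and $\tau'$ differ. If no block of $U$ is within distance $k$ of $E$, then $Z_U(\tau)=Z_U(\tau')$. Otherwise, \eqref{eq:approx} holds for both configurations with the same $Z_*$ and $\varphi$. Apply item 2 of Lemma~\ref{lem:K} to the ferromagnet on $U\cup E$ obtained by fixing the remaining spins. The laws of $\sigma_W$ given $\tau$ and given $\tau'$ have a ratio between $e^{-16K(E,W)}$ and $e^{16K(E,W)}$. Hence
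\[
|\mu(\varphi|\tau)-\mu(\varphi|\tau')|\leqslant\varepsilon\sup|\varphi-1|\leqslant\varepsilon/4\,.
\]
It follows that $|Z_U(\tau)-Z_U(\tau')|\leqslant\varepsilon|Z_*|/2\leqslant\varepsilon|Z_U(\tau')|$, which is (b).

The lemma follows from (a) with $U=\La$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
On the disc $|t|<\theta(\beta)$, the functions $|\La|^{-1}\ln\mu_{\La,\beta,0}(e^{tM_\La})$ are analytic. They vanish at $0$ and have real part at most $|t|$, so they form a normal family. Along cubes they converge on the real axis, hence locally uniformly on the disc. Therefore $\cum_{2n}(M_\La)/|\La|\to\chi_{2n}$.

Let $a_n=(-1)^{n-1}\chi_{2n}/(2n-1)!$. By \eqref{eq:LY}, $a_n$ is the limit of $2|\La|^{-1}\sum_j\alpha_j^{-2n}$, where all $\alpha_j\geqslant\theta(\beta)$. This bound, and Jensen's inequality with weights proportional to $\alpha_j^{-2}$, give
\[
a_1(a_2/a_1)^{n-1}\leqslant a_n\leqslant a_1\theta(\beta)^{-2(n-1)}\,.
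\]
Here $a_1=\chi$. Lemmas~\ref{lem:four} and~\ref{lem:zerofree}, with the case $n=2$ above, yield
\[
c\chi\xi^3\leqslant a_2/a_1\leqslant\theta(\beta)^{-2}\leqslant C\chi\xi^3\,.
\]
Both items follow.
\end{proof}

\section{Application to the Glauber dynamics}\label{sec:dynamics}

In the Glauber dynamics for $\mu=\mu_{\La,\beta,h}$, each spin is resampled at rate one from its conditional law. For $f\geqslant0$, write $\Ent_\mu f=\mu(f\ln f)-\mu(f)\ln\mu(f)$, and let $\Ent_xf$ be the same quantity for the law of $\sigma_x$ given the other spins. For a probability measure $\nu=f\mu$, the relative entropy and its rate of dissipation along the dynamics are
\[
\mathcal H(\nu|\mu)=\Ent_\mu f\,,\qquad\mathcal I(\nu|\mu)=\sum_{x\in\La}\mu\big(\Cov_x(f,\ln f)\big)\geqslant\sum_{x\in\La}\mu(\Ent_xf)\,.
\]

\begin{theorem}\label{thm:dynamics}
There exist $C,z\in(0,\infty)$ such that, for all $\beta\in[\beta_c/2,\beta_c]$, $L\geqslant1$, $\La\subset\La_L$, $h\in\R^\La$ and $f\geqslant0$,
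\begin{equation}\label{eq:AT}
\Ent_\mu f\leqslant C\min(L,\xi)^z\sum_{x\in\La}\mu(\Ent_xf)\,.
\end{equation}
In particular, the inverse spectral gap is at most $C\min(L,\xi)^z$. If $|h|\leqslant6\beta_c$, which covers all boundary conditions, the total variation mixing time is at most $C\min(L,\xi)^z\ln(2L)$.
\end{theorem}

The proof is the two-block recursion of \cite{Cesi}. At criticality we run it as in \cite{LS}, with Theorem~\ref{thm:decoupling} in place of planar crossing estimates.

\begin{proof}
\emph{(Step 1: two blocks.)} For disjoint $A,B\subset\La$, we claim that
\begin{equation}\label{eq:twoblock}
\Ent_\mu f\leqslant e^{16K(A,B)}\Big[\mu\big(\Ent(f|\sigma_A)\big)+\mu\big(\Ent(f|\sigma_B)\big)\Big]\,.
\end{equation}
Let $\tilde\mu$ be obtained by sampling $\sigma_A$ and $\sigma_B$ independently from their marginals, and the other spins from $\mu(\cdot|\sigma_A,\sigma_B)$. Relative entropy with respect to a product measure is superadditive. By the chain rule, \eqref{eq:twoblock} therefore holds for $\tilde\mu$ with constant $1$.

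Each of the three entropy terms is an infimum of integrals of the nonnegative function $f\ln(f/u)-f+u$. The infimum runs over positive $u$ that are constant, functions of $\sigma_A$, or functions of $\sigma_B$, respectively. Since $e^{-8K}\leqslant\mu/\tilde\mu\leqslant e^{8K}$, the claim follows as in \cite{HS}.

\emph{(Step 2: a polynomial bound.)} For a rectangular box $\mathcal R$, let $\alpha(\mathcal R)$ be the least constant such that $\Ent_\mu f\leqslant\alpha(\mathcal R)\sum_x\mu(\Ent_xf)$ for all $\La\subset\mathcal R$, all $h$ and all $f$. It equals $1$ for a single site.

Suppose that the longest side of $\mathcal R$ has $n\geqslant2$ sites. Let $A$ and $B$ be the first and last $\lceil n/3\rceil$ layers in that direction. Their distance is at least $n/6$, so $K(A\cap\La,B\cap\La)\leqslant C$. Conditioning on spins only changes the field. Hence \eqref{eq:twoblock} gives
\[
\alpha(\mathcal R)\leqslant C_1\max\big(\alpha(\mathcal R\setminus A),\alpha(\mathcal R\setminus B)\big)\,.
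\]
Both smaller boxes have volume at most $2|\mathcal R|/3$. Thus $\alpha(\mathcal R)\leqslant|\mathcal R|^{z_0}$, with $z_0=\ln C_1/\ln(3/2)$.

\emph{(Step 3: beyond the correlation length.)} Suppose now that $n\geqslant\max(\xi^4,n_0)$, for a large constant $n_0$. Choose $s=\lfloor\sqrt n\rfloor$ disjoint slabs of width $\lfloor\sqrt n/4\rfloor$ in the middle third of the longest side. For each slab, let $A$ and $B$ be the parts of $\mathcal R$ on its two sides. Theorem~\ref{thm:decoupling} gives
\[
K(A\cap\La,B\cap\La)\leqslant Cn^{3/2}e^{-cn^{1/4}}\leqslant n^{-1/2}\,.
\]
Average \eqref{eq:twoblock} over the $s$ choices. Each site is counted twice for at most one of them, so
\[
\alpha(\mathcal R)\leqslant(1+Cn^{-1/2})\max\alpha(\mathcal R')\,,
\]
where $\mathcal R'$ ranges over the sub-boxes obtained by shortening that side to at most $3n/4$. Along an iteration, each of the three side lengths decreases geometrically, so the product of these factors is bounded. We stop when all sides are smaller than $\max(\xi^4,n_0)$ and apply Step 2. Since $\xi\geqslant c$, this gives $\alpha(\mathcal R)\leqslant C\xi^{12z_0}$. Together with Step 2, it proves \eqref{eq:AT} with $z=12z_0$.

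The spectral gap bound follows by linearizing \eqref{eq:AT}. The inequality also gives exponential decay of $\mathcal H$ at rate $c\min(L,\xi)^{-z}$. When $|h|\leqslant6\beta_c$, the initial entropy is at most $C|\La|$, and Pinsker's inequality gives the mixing time.
\end{proof}

At $\beta_c$, the constant in \eqref{eq:AT} diverges with the volume, but a nonlinear inequality holds uniformly. Monmarch\'e \cite{Monmarche} obtained such an inequality for the critical continuous Curie--Weiss model by optimizing over a family of defective log-Sobolev inequalities. We use the same optimization.

\begin{corollary}\label{cor:loja}
Let $\mu=\mu_{\La,\beta_c,h}$, with $\La\subset\Z^3$ finite and $|h|\leqslant6\beta_c$. For every probability measure $\nu$,
\[
\frac{\mathcal H(\nu|\mu)}{|\La|}\leqslant C\Big(\frac{\mathcal I(\nu|\mu)}{|\La|}\Big)^{\frac1{z+1}}\,.
\]
Consequently, from any initial condition, the law $\nu_t$ of the dynamics satisfies $\mathcal H(\nu_t|\mu)\leqslant C|\La|t^{-1/z}$ for all $t>0$.
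\end{corollary}

\begin{proof}
Write $H=\mathcal H(\nu|\mu)/|\La|$ and $I=\mathcal I(\nu|\mu)/|\La|$. For $k\geqslant1$, let $\Gamma$ be the set of points of $\La$ having a coordinate in a given residue class modulo $k$. The class can be chosen so that $|\Gamma|\leqslant3|\La|/k$.

Every configuration on $\Gamma$ has probability at least $c^{|\Gamma|}$, so the relative entropy of the marginals on $\Gamma$ is at most $C|\Gamma|$. Given $\sigma_\Gamma$, the measure $\mu$ is a product over cells of side less than $k$. The chain rule, tensorization and \eqref{eq:AT} give
\[
H\leqslant Ck^zI+C/k\,.
\]
If $0<I\leqslant1$, take $k=\lceil I^{-1/(z+1)}\rceil$. If $I=0$, let $k\to\infty$, and if $I>1$, use $H\leqslant C$. This proves the first claim. Along the dynamics we then have $H'=-I\leqslant-cH^{z+1}$, which integrates to the second.
\end{proof}

\end{document}
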